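\documentclass[12pt]{amsart}

\usepackage[margin=2.7cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}

\title{Smooth Weinstein Skeleta and the Stable Nearby Lagrangian Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far a Weinstein skeleton without singularities is from being unique. This is the subject of Arnold's nearby Lagrangian conjecture, which is false in general. We show that the problem becomes homotopy theoretic after stabilization: two closed exact Lagrangians in a cotangent bundle become Hamiltonian isotopic after multiplication by a sphere and a circle exactly when they have twisted generating families which are homotopic at infinity. It follows that (1) the cotangent bundle of any closed manifold contains only finitely many closed exact Lagrangians up to stable Hamiltonian isotopy, (2) the nearby Lagrangian conjecture is stably true for every manifold of dimension at most three, and (3) a Lagrangian is stably isotopic to the zero section if and only if it has a generating family quadratic at infinity. The same method shows that in any Liouville manifold, concordant closed exact Lagrangians become Hamiltonian isotopic after multiplication by a two-torus.
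\end{abstract}

\maketitle

\section{Introduction}

A Weinstein manifold retracts along its Liouville flow onto an isotropic skeleton, and one would like to study the manifold through this skeleton in the way that a surface is studied through a ribbon graph. This program has two parts. The first is to find a skeleton with manageable singularities. Nadler's arboreal singularities \cite{Na} suffice in dimension four by work of Starkston \cite{St}, and for polarized manifolds by work of \'Alvarez-Gavela, Eliashberg and Nadler \cite{AGEN}. The second part, also put forward in \cite{St}, is to understand how different skeleta of the same manifold are related. This is already difficult when there are no singularities at all. The zero section is a skeleton of $T^*M$, any other smooth skeleton is a closed exact Lagrangian, and the assertion that all closed exact Lagrangians in $T^*M$ are Hamiltonian isotopic is Arnold's nearby Lagrangian conjecture. In this paper we reduce the stable form of this problem to homotopy theory.

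The conjecture is known for a few manifolds of dimension at most two, including $S^2$ \cite{Hi} and $T^2$ \cite{DGI}. In higher dimensions, the general results we know of constrain a closed exact Lagrangian $L\subset T^*M$ without constructing an isotopy. The projection $L\to M$ is a simple homotopy equivalence \cite{Ab,Kr,AK}. Abouzaid, Courte, Guillermou and Kragh \cite{ACGK} showed that $L$ has a twisted generating family whose behavior at infinity is described by Waldhausen's space of tubes, and this has been used to restrict the Gauss map and the normal invariant of $L$ \cite{ACGK,AACK} and to define higher torsion invariants \cite{AGIS}. Recently the conjecture was disproved for $M=S^9\times S^{N-1}$ with $N$ large \cite{OAI} (see also the account in \cite{Xi}). The counterexample is detected by the tube at infinity of a generating family. We will show that after stabilization there is no other kind of obstruction.

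Throughout, $M$ is a closed connected manifold, and closed Lagrangians are embedded and connected.

\begin{definition}
Two closed exact Lagrangians $L_0,L_1\subset T^*M$ are \emph{stably isotopic} if there is a closed connected manifold $P$ such that $L_0\times P$ and $L_1\times P$ are Hamiltonian isotopic in $T^*M\times T^*P$.
\end{definition}

Our main result is the following criterion. Its second condition is explained in section \ref{s:families}. That condition only involves a homotopy of functions without fiberwise critical points near infinity, and nothing is required of the Lagrangians which these functions generate along the way.

\begin{theorem}\label{thm:main}
For closed exact Lagrangians $L_0,L_1\subset T^*M$ the following are equivalent.
\begin{enumerate}
\item $L_0$ and $L_1$ are stably isotopic.
\item $L_0$ and $L_1$ are generated by homotopic tame twisted generating families.
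\item $L_0\times S^N\times S^1$ and $L_1\times S^N\times S^1$ are Hamiltonian isotopic for all large $N$.
\end{enumerate}
Moreover, a closed exact Lagrangian is stably isotopic to the zero section if and only if it has an ordinary generating family which is quadratic at infinity.
\end{theorem}

The last sentence is a stable converse to Sikorav's theorem \cite{Si} that a Lagrangian isotopic to the zero section has such a generating family. Combining Theorem \ref{thm:main} with what is known about the space of tubes gives two unconditional results.

\begin{theorem}\label{thm:finite}
For every $M$, there are only finitely many stable isotopy classes of closed exact Lagrangians in $T^*M$.
\end{theorem}

\begin{theorem}\label{thm:low}
If $\dim M\leq 3$, then every closed exact Lagrangian in $T^*M$ is stably isotopic to the zero section. The same holds if $\dim M\leq 7$ and $H^4(M;\Z/p)=0$ for all odd primes $p$.
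\end{theorem}

Theorem \ref{thm:low} covers all surfaces and all $3$-manifolds, as well as $S^5$, $S^6$, $S^7$ and the real projective spaces of dimension at most seven. In these cases, pushing the canonical Weinstein structure forward along the isotopy shows that every closed exact Lagrangian is stably a skeleton, and that all of these skeleta are related by Hamiltonian isotopies.

The proofs come in two stages, in sections \ref{s:doubles} and \ref{s:counting}. The first stage constructs the isotopies. As in the work of Eliashberg and Gromov \cite{EG}, we regard a generating family $F$ of $L$ as the graph $\Gamma$ of $dF$. This is an embedded Lagrangian for every $F$, and it contains $L$ as a slice. We take a compact piece of $\Gamma$, form its Legendrian double, and put a stop between the two sheets. When the sheets are far apart, $F$ can be deformed freely without the double meeting the stop. When they are close together away from the stop, the $s$-cobordism theorem lets us retract the double onto the product of $L$ with a sphere. Since the complement of the stop embeds in $J^1(M\times S^N)$, we obtain a Legendrian isotopy there, and one more circle factor makes it Hamiltonian. These steps make sense in any Liouville manifold, where they give the following.

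\begin{theorem}\label{thm:conc}
Let $L_0,L_1$ be closed exact Lagrangians in a Liouville manifold $X$.
\begin{enumerate}
\item If their Legendrian lifts to $X\times\R$ are Legendrian isotopic, then $L_0\times S^1$ and $L_1\times S^1$ are Hamiltonian isotopic in $X\times T^*S^1$.
\item If they are the ends of an exact Lagrangian concordance in $X\times T^*\R$, then $L_0\times T^2$ and $L_1\times T^2$ are Hamiltonian isotopic in $X\times T^*T^2$.
\end{enumerate}
\end{theorem}

Biran and Cornea conjectured that the ends of such a concordance are Hamiltonian isotopic without any stabilization (see \cite{Su}).

Several of the ingredients come from earlier work. Doubles were used by Guillermou \cite{Gu} and in \cite{ACGK} to construct sheaves and generating families. Courte and Ekholm \cite{CoE} shrink a thin double to show that the double of a Lagrangian disk is an unknot. The observation that a steep dilation removes Reeb chords is the mechanism behind the counterexample of \cite{OAI}, and we combine it with a version of Mather's mapping torus trick \cite{Ma}. Courte and Shende \cite{CS} classify the generating families of a fixed Legendrian. Our question is the opposite one, whether a generating family determines the Lagrangian.

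In the second stage we put the twisted generating families of \cite{ACGK} into a form to which the first stage applies, and count their homotopy classes. We do not remove the stabilization, and the dimension $N$ which we need depends on the Lagrangians. We also give only an upper bound on the number of stable isotopy classes, and do not determine which homotopy classes are realized in a given $T^*M$.

The paper is arranged as follows. Section \ref{s:setup} fixes notation and states the results which we quote. Section \ref{s:doubles} proves Theorem \ref{thm:conc} and the implication (2)$\Rightarrow$(3) of Theorem \ref{thm:main}. It uses nothing about tubes. Section \ref{s:counting} completes the proof of Theorem \ref{thm:main} and proves Theorems \ref{thm:finite} and \ref{thm:low}.

\section{Technical set-up}\label{s:setup}

\subsection{Legendrians, traces and doubles}\label{s:leg}

Let $(X,\lambda)$ be a Liouville manifold, with complete Liouville flow $\psi^t$. Its contactization is $X\times\R$ with the form $\alpha=dz-\lambda$. For $X=T^*M$ this is $J^1M$. The \emph{dilations} $d^t(w,z)=(\psi^t(w),e^tz)$ form a contact isotopy. A contact embedding is \emph{strict} if it preserves the contact forms.

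A Legendrian in $X\times \R$ is \emph{chord-free} if its projection to $X$ is injective. A closed exact Lagrangian $L$ has a chord-free Legendrian lift, unique up to translation in $z$, which we also denote by $L$. An isotopy through closed chord-free Legendrians projects to an exact Lagrangian isotopy, which is induced by a compactly supported Hamiltonian isotopy. Given Legendrians $\Lambda\subset X\times\R$ and $\Lambda'\subset X'\times\R$, we write $\Lambda\oplus\Lambda'\subset X\times X'\times\R$ for their product with the $z$ coordinates added. It is embedded if one factor is chord-free. When $\Lambda'$ is the zero section of $J^1P$ we write $\Lambda\times P$.

The \emph{trace} of a smooth family of Legendrian embeddings $j_b:\Lambda\to X\times\R$, $b\in B$, is the Legendrian
$$\{(j_b(y),\,b,\,\alpha(\partial_bj_b(y)))\}\subset (X\times\R)\times T^*B$$
in the contactization of $X\times T^*B$. It is chord-free if every $j_b$ is. Conversely, the \emph{slice} over $b$ of a Legendrian in this contactization is obtained by restricting to the fiber over $b$ and forgetting the covector. Over a ball on which its projection to $B$ is a proper submersion, the Legendrian is the trace of its slices.

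Let $\Gamma$ be a compact manifold with boundary, and let $\rho:\Gamma\to[0,\infty)$ be a smooth function which vanishes exactly on $\partial\Gamma$, with $d\rho\neq0$ there. For any smooth function $F$ on $\Gamma$ and any $s>0$, the two sheets $j^1(F\pm s\rho^{3/2})$ join along a cusp edge to form a closed embedded Legendrian in $J^1\Gamma$. We call it a \emph{double}. If $\Gamma$ is a Legendrian, a \emph{standard neighborhood} of $\Gamma$ is a strict contact embedding of a neighborhood of the zero section of $J^1\Gamma$ which is the identity on $\Gamma$. By the relative form of Weinstein's theorem, standard neighborhoods given near disjoint compact subsets of $\Gamma$ extend, after shrinking, to one of all of $\Gamma$. In any standard neighborhood, the $1$-jet of a small constant $s$ is the translate of $\Gamma$ by $s$ in the $z$ direction.

\subsection{Generating families}\label{s:families}

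A smooth function $F(x,u)$ on $M\times\R^N$ \emph{generates} a Legendrian $L\subset J^1M$ if $0$ is a regular value of $\nabla_uF$, and $(x,u)\mapsto(x,\partial_xF,F)$ maps $\{\nabla_uF=0\}$ diffeomorphically onto $L$. It is \emph{quadratic at infinity} if it differs from a nondegenerate quadratic form in $u$ by a compactly supported function.

\begin{theorem}[\cite{Si,Cha,Che}]\label{thm:chekanov}
Let $B$ be a closed manifold. Every Legendrian in $J^1B$ which is Legendrian isotopic to the zero section has a generating family quadratic at infinity.
\end{theorem}

\begin{theorem}[\cite{AK}]\label{thm:AK}
For a closed exact Lagrangian $L\subset T^*M$, the projection $L\to M$ is a simple homotopy equivalence.
\end{theorem}

We need a twisted version of generating families, and it will be convenient to define it globally. Use coordinates $(v,\eta,z)$ on $J^1\R^N$, with contact form $dz-\eta\,dv$. Linear symplectic maps preserve $\eta\,dv-v\,d\eta$, so they lift to strict contactomorphisms which preserve $z-\frac12\langle\eta,v\rangle$. Thus if $V\to M$ is a real vector bundle, a symplectic bundle isomorphism $A:V\oplus V^*\to M\times T^*\R^N$ gives strict contactomorphisms $A_x:J^1V_x\to J^1\R^N$. These assemble to a strict contactomorphism
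$$\widehat A:J^1V\to J^1(M\times\R^N).$$
In a local trivialization it is given by $(x,p,y)\mapsto(x,\,p+\alpha(\partial_xA_x(y)),\,A_x(y))$.

\begin{definition}
A \emph{twisted generating family} of rank $N$ is a triple $(V,A,F)$, with $V$ and $A$ as above and $F:V\to\R$ smooth. Its \emph{graph} is the Legendrian $\Gamma=\widehat A(j^1F)$. The family is \emph{tame} if $v:\Gamma\to\R^N$ is proper. It \emph{generates} $L\subset J^1M$ if $0$ is a regular value of $v|_\Gamma$ and the projection to $J^1M$ maps $v^{-1}(0)$ diffeomorphically onto $L$. Two tame families are \emph{homotopic} if they are the two ends of a tame family over $M\times[0,1]$.
\end{definition}

The graph is always chord-free and diffeomorphic to $V$. It is the trace of the Legendrians $\Gamma_x=A_x(j^1F_x)\subset J^1\R^N$. Adding to $F$ a function with bounded fiber derivative preserves tameness and the homotopy class, so this class only depends on the behavior of $F$ at infinity. Replacing $(V,A,F)$ by $(V\oplus\R,A\oplus\mathrm{id},F)$ raises the rank by one. This preserves tameness, homotopies and the generated Legendrian.

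An ordinary generating family is the case where $V$ is trivial and $A(u,p_u)=(p_u,-u)$. Then $\Gamma_x$ is the Legendre transform $\ell(F_x)$, where
$$\ell(f)=\{(\nabla f(u),\,-u,\,f(u)-\langle u,\nabla f(u)\rangle): u\in\R^N\}\subset J^1\R^N,$$
and tameness means that $\nabla_uF$ is proper.

\subsection{Tubes}\label{s:tubes}

This subsection is only used in section \ref{s:counting}. We use the model of Waldhausen's tubes from \cite{AACK} (see also \cite{AGIS}). Let $\cT_n$ be the space of $C^1$ functions on $\R^n$ which are positively homogeneous of degree two, have no critical point other than the origin, and can be joined through such functions to a nondegenerate quadratic form. Let $\cQ_n\subset\cT_n$ consist of the nondegenerate quadratic forms. Direct sum makes $\cQ=\coprod\cQ_n$ a monoid which acts on $\cT=\coprod\cT_n$.

A \emph{twisted tube} over a compact manifold consists of a finite ordered open cover $\{M_i\}$, together with continuous maps $g_i:M_i\to\cT_{n_i}$ and $q_{ij}:M_i\cap M_j\to\cQ_{n_j-n_i}$ for $i<j$, such that $g_j=g_i\oplus q_{ij}$. This forces $q_{ik}=q_{ij}\oplus q_{jk}$ on triple intersections. Two twisted tubes over $M$ are \emph{concordant} if, up to refinement of the covers, they are the ends of a twisted tube over $M\times[0,1]$.

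\begin{theorem}[\cite{ACGK,AACK}]\label{thm:ACGK}
\begin{enumerate}
\item For every closed exact Lagrangian $L\subset T^*M$ there are a twisted tube $(g_i,q_{ij})$ over $M$ and smooth functions $F_i:M_i\times\R^{n_i}\to\R$ such that $F_i$ generates $L$ over $M_i$, $F_j=F_i\oplus q_{ij}$ over $M_i\cap M_j$, and $|\nabla_u(F_i-g_i)|=o(|u|)$ locally uniformly on $M_i$.
\item Concordance classes of twisted tubes over $M$ correspond to homotopy classes of maps from $M$ to the bar construction $\cB=B(\cT,\cQ)$. This space is connected, and there is a homotopy fiber sequence $BO\to\cT_\infty\to\cB$, where $\cT_\infty$ is Waldhausen's stable tube space and the first map is the rigid tube map.
\end{enumerate}
\end{theorem}

Let $\cH$ denote the stable smooth $h$-cobordism space of a point, so that $\pi_i\cH=\pi_{i+1}\mathrm{Wh}^{\mathrm{Diff}}(*)$.

\begin{theorem}\label{thm:Ktheory}
\begin{enumerate}
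\item \emph{(Waldhausen \cite{Wa}.)} The rigid tube map extends to a map from the fiber sequence $G/O\to BO\to BG$ to a fiber sequence $\cH\to\cT_\infty\to BG$, which is the identity on $BG$.
\item \emph{(B\"okstedt \cite{Bo}, Dwyer \cite{Dw}.)} The induced map $hw:G/O\to\cH$ is a rational equivalence, and the homotopy groups of $\cH$ are finitely generated.
\item \emph{(Rognes \cite{Ro}; see \cite{BM,DEKM} for odd primes.)} For $i\leq7$, both $\pi_i(G/O)$ and $\pi_i\cH$ are $\Z/2$ if $i=2,6$, are $\Z$ if $i=4$, and vanish otherwise. In this range $hw$ is an isomorphism at the prime $2$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{c:B}
All homotopy groups of $\cB$ are finite. For $i\leq7$ they vanish, except possibly for $\pi_4\cB$, which is cyclic of odd order.
\end{cor}

\begin{proof}
The fiber sequences give $\pi_i\cB\cong\pi_i(\cT_\infty,BO)\cong\pi_i(\cH,G/O)$. The claims follow from the long exact sequence of $hw$.
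\end{proof}

\section{Doubles and stable isotopies}\label{s:doubles}

\subsection{From Legendrian to Hamiltonian isotopies}

We begin with the last step of the construction, which is part (1) of Theorem \ref{thm:conc}.

\begin{prop}\label{p:circle}
If two closed chord-free Legendrians $L_0,L_1\subset X\times\R$ are Legendrian isotopic, then $L_0\times S^1$ and $L_1\times S^1$ are isotopic through chord-free Legendrians.
\end{prop}

\begin{proof}
Let $j_s$, $s\in[0,1]$, be the isotopy, and put $H_s=\alpha(\partial_sj_s)$. By compactness $|H_s|\leq C$ for some $C$. The projections of the $j_s$ to $X$ are immersions, so there is also a $c>0$ such that for every $s$, two distinct points of $j_s$ with the same projection have heights differing by at least $c$.

For smooth functions $f:S^1\to[0,1]$ and $h:S^1\to\R$, let $\Lambda(f,h)$ be the trace of the family $\theta\mapsto d^{h(\theta)}\circ j_{f(\theta)}$. Its covector coordinate in $T^*S^1$ is
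$$e^{h}\,(f'H_f+h'z),$$
where $z$ is the height before dilating. Two points of $\Lambda(f,h)$ with the same projection to $X\times T^*S^1$ lie over the same $\theta$, and come from points of $j_{f(\theta)}$ with the same projection to $X$. The differences of $H$ and $z$ at these points satisfy $f'\Delta H+h'\Delta z=0$. Hence $\Lambda(f,h)$ is chord-free provided that
\begin{equation}\label{e:steep}
\text{at each }\theta,\text{ either } f(\theta)\in\{0,1\}\ \text{ or }\ c\,|h'(\theta)|>2C\,|f'(\theta)|.
\end{equation}

Choose disjoint arcs $I_0,I_1\subset S^1$ and a function $f$ equal to $0$ on $I_0$ and to $1$ on $I_1$. Fix $K>2C\max|f'|/c$. For $i=0,1$ choose $h_i:S^1\to\R$ with $h_i'\geq K$ outside $I_i$. This is possible because $h_i$ may decrease as fast as necessary inside $I_i$. Now join the pairs
$$(0,0),\quad(0,h_0),\quad(f,h_0),\quad(f,h_1),\quad(1,h_1),\quad(1,0)$$
by straight line segments. Condition \eqref{e:steep} is clear on the first and last segments. On the second segment, the first function vanishes on $I_0$, and $h_0'\geq K$ elsewhere. The fourth segment is the same with $I_1$ and $h_1$. On the third, $f\in\{0,1\}$ on $I_0\cup I_1$, and both $h_0'$ and $h_1'$ are at least $K$ elsewhere. Finally, $\Lambda(0,0)=L_0\times S^1$ and $\Lambda(1,0)=L_1\times S^1$.
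\end{proof}

\subsection{The complement of the stop}

Let $Y=X\times J^1\R^N$, with contact form $dz-\lambda-\eta\,dv$. The \emph{stop} is the closed subset
$$Z=\{v=0,\ z=0\}\subset Y.$$
For $T>0$, let $\sigma_T\subset J^1\R^N$ be the Legendrian sphere with front $z=\pm T(1-|v|^2)^{3/2}$. If $L\subset X\times\R$ is chord-free and $|z|<T/2$ on $L$, then $L\oplus\sigma_T$ is an embedded Legendrian in $Y\setminus Z$.

\begin{lemma}\label{l:stop}
There is a contact embedding $E:Y\setminus Z\to X\times J^1S^N$ such that for every closed $L$ and every $T$ as above, $E(L\oplus\sigma_T)$ is Legendrian isotopic to $L\times S^N$.
\end{lemma}

\begin{proof}
On $J^1\R^N$ define the $\R^{N+1}$-valued functions
$$a=(v,\ 2z-\langle\eta,v\rangle),\qquad \xi=(-\eta,\ 1).$$
Then $dz-\eta\,dv=\frac12(\xi\cdot da-a\cdot d\xi)$, and $a$ vanishes exactly on $\{v=0,z=0\}$. Away from this set put $\theta=a/|a|$, $\zeta=\xi/|a|$ and $\kappa=|a|^{-2}$. We find
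$$\kappa\,(dz-\eta\,dv)=\tfrac12(\zeta\cdot d\theta-\theta\cdot d\zeta)=d\left(-\tfrac12\,\theta\cdot\zeta\right)+\zeta\cdot d\theta.$$
Therefore $\iota=(\theta,\,-\zeta|_{T_\theta S^N},\,-\frac12\theta\cdot\zeta)$ is a contact map to $J^1S^N$ with conformal factor $\kappa$. It is injective, since it determines $\theta$ and $\zeta$, and the last coordinate of $\zeta$ is $1/|a|$. The form $\lambda$ vanishes on the Liouville vector field, so
$$E(w,y)=(\psi^{\log\kappa(y)}(w),\,\iota(y))$$
is a contact embedding.

The dilations of $Y$ preserve $Z$, and they act on $L$ by a Legendrian isotopy. So we may assume that $T=1$. For $|c|\leq\frac12$, let $\sigma^c$ be the translate of $\sigma_1$ by $c$ in the $z$ direction. It is parametrized by $(v,t)\in S^N$, with $\eta=-3tv$ and $z=t^3+c$. Along $\sigma^c$ we have $a=(v,\,3t-t^3+2c)$. Write $|v|=\sin\varphi$ and $t=\cos\varphi$. The image of $a$ is the hypersurface of revolution with profile $(\sin\varphi,\,3\cos\varphi-\cos^3\varphi+2c)$. The determinant of this curve and its velocity is
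$$-(2-\sin^2\varphi+2\sin^4\varphi+2c\cos\varphi)<0.$$
Thus the hypersurface is star-shaped about the origin, and $\theta:\sigma^c\to S^N$ is a diffeomorphism. It follows that $\iota(\sigma^c)$ is the $1$-jet of a function $f(c,\cdot)$ on $S^N$. Translation in $z$ has contact Hamiltonian $1$, so $\partial_cf=\kappa>0$. Consequently
$$E(L\oplus\sigma_1)=\left\{\left(\psi^{\log\partial_cf(z,\theta)}(w),\ \theta,\ \partial_\theta f(z,\theta),\ f(z,\theta)\right):(w,z)\in L,\ \theta\in S^N\right\}.$$
The right hand side is an embedded Legendrian for every function $f$ on $[-\frac12,\frac12]\times S^N$ with $\partial_cf>0$. These functions form a convex set, and $f(c,\theta)=c$ gives $L\times S^N$.
\end{proof}

\subsection{Retracting a double}

Let $\Gamma\subset Y$ be a compact chord-free Legendrian with boundary. For a subset $B\subset\R^N$, write $\Gamma|_B$ for the part of $\Gamma$ on which $v\in B$.

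\begin{definition}
Let $B$ be a closed ball centered at $0$. A \emph{thickening} of $\Gamma$ over $B$ is a smooth family of closed embedded Legendrians $D_s\subset Y$, $0<s\leq T$, with the following properties.
\begin{itemize}
\item $D_s|_B$ is the union of the two translates of $\Gamma|_B$ by $\pm s$ in the $z$ direction.
\item For small $s$, $D_s$ is the double $j^1(\pm s\rho^{3/2})$ in a fixed standard neighborhood of $\Gamma$, where $\rho$ is a fixed function equal to $1$ near $\Gamma|_B$.
\end{itemize}
\end{definition}

The next proposition is the key step. It says that a thick double only remembers the slice of $\Gamma$ over the origin.

\begin{prop}\label{p:retract}
Let $D_s$, $0<s\leq T$, be a thickening of $\Gamma$ over $B$. Suppose that
\begin{enumerate}
\item $v:\Gamma|_B\to B$ is a submersion, and the slice over $0$ is an embedded chord-free Legendrian $L\subset X\times\R$ on which $|z|<T/2$;
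\item the closure of $\Gamma\setminus\Gamma|_B$ is a product cobordism from $\Gamma|_{\partial B}$ to $\partial\Gamma$.
\end{enumerate}
Then $D_T$ is Legendrian isotopic to $L\oplus\sigma_T$ in $Y\setminus Z$.
\end{prop}

\begin{proof}
The hypotheses persist when $B$ is shrunk. Being embedded and chord-free is an open condition, so we may assume that it holds for all slices $L_v$, $v\in B$. Write $B_r$ for the ball of radius $r$. Rescaling $v$ is a contact isotopy which preserves $Z$, so we may also assume that $B=B_4$.

\emph{Step 1: make $\Gamma$ a product near the origin.} Choose a smooth map $\chi:B_4\to B_4$ which vanishes near $B_3$ and is the identity near $\partial B_4$. Put $\chi_\tau=(1-\tau)\mathrm{id}+\tau\chi$, and replace $\Gamma|_B$ by the trace of the family $v\mapsto L_{\chi_\tau(v)}$. These traces are chord-free, so their translates by $s$ and $-s$ are disjoint. We can therefore make the same replacement in both sheets of every $D_s$. The slice over $0$ is always $L$, so this moves $D_T$ by an isotopy in $Y\setminus Z$. Keeping the same notation for the result, we now have $\Gamma|_{B_3}=L\times B_3$, and likewise over a slightly larger ball.

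We also change the standard neighborhood. The new one agrees with the old one near the closure of $\{\rho\neq1\}$, and near $\Gamma|_{B_3}$ it is the product of a standard neighborhood of $L$ with $T^*\R^N$. Where $\rho$ is constant the double does not depend on the neighborhood, so $D_s$ is still the double $j^1(\pm s\rho^{3/2})$ for small $s$.

\emph{Step 2: make the double thin away from the origin.} Let $\beta:\R^N\to[0,1]$ be a bump function with $\beta(0)=1$ and support in the interior of $B_1$. Put
$$\delta_s(v)=s+(T-s)\beta(v)>0.$$
Let $D'_s$ be equal to $D_s$ outside $B_1$, and to the two sheets $L\oplus j^1(\pm\delta_s)$ over $B_1$. These sheets are disjoint, because $L$ is chord-free and $\delta_s>0$. Over $v=0$ their heights are those of $L$ shifted by $\pm T$, so they miss $Z$. Thus $D'_s$ is a Legendrian isotopy in $Y\setminus Z$, starting at $D'_T=D_T$.

\emph{Step 3: retract the thin part.} By hypothesis (2), there is an isotopy of codimension zero submanifolds $\Gamma_\tau\subset\Gamma$ from $\Gamma_0=\Gamma$ to $\Gamma_1=\Gamma|_{B_3}$, all of which contain $\Gamma|_{B_3}$. Choose a smooth family of functions $\rho_\tau$ on $\Gamma_\tau$ as in section \ref{s:leg}, equal to $1$ over $B_2$, such that $\rho_0=\rho$ and $\rho_1$ is a function of $v$ alone.

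Fix $s$ so small that all the doubles $j^1(\pm s\rho_\tau^{3/2})$ lie in the standard neighborhood, and that their parts coming from $\Gamma\setminus\Gamma|_{B_2}$ do not lie over $B_1$. Over $B_1$ each of these doubles is then the union of the translates of $L\times B_1$ by $\pm s$. Replace this part by $L\oplus j^1(\pm\delta_s)$, as in step 2. The result is a Legendrian isotopy which starts at $D'_s$ and is constant over $B_1$. In particular it misses $Z$.

\emph{Step 4: standardize.} This isotopy ends at $L\oplus j^1(\pm T\varrho^{3/2})$, where $\varrho$ is a function on $B_3$ as in section \ref{s:leg} with $\varrho(0)=1$. Rescale $v$ to replace $B_3$ by $B_1$, and interpolate linearly between $\varrho$ and $1-|v|^2$. The Legendrians in this family are embedded because $L$ is chord-free, and they miss $Z$ because $\varrho(0)=1$ throughout. The last one is $L\oplus\sigma_T$.
\end{proof}

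\subsection{Concordances}

An \emph{exact Lagrangian concordance} from $L_0$ to $L_1$ is an embedded exact Lagrangian in $X\times T^*\R$ which equals $L_0\times(-\infty,-1]$ over $v\leq-1$ and $L_1\times[1,\infty)$ over $v\geq1$, and whose part over $[-1,1]$ is a compact product cobordism.

\begin{proof}[Proof of Theorem \ref{thm:conc}]
Part (1) is Proposition \ref{p:circle}. For part (2), take $N=1$, and let $\Gamma\subset Y$ be a Legendrian lift of the part of the concordance over $[-4,4]$. Choose $T$ with $|z|<T/2$ on $\Gamma$. Choose a function $\rho(v)$ on $[-4,4]$ as in section \ref{s:leg} which equals $1$ on $[-3,3]$. Define $D_s$ by adding $\pm s\rho^{3/2}$ to the coordinate $z$ on $\Gamma$, and its derivative to $\eta$. Over $[-3,3]$, $D_s$ consists of two translates of a chord-free Legendrian. Over each remaining interval it is the sum of $L_0$ or $L_1$ with a cusp. So it is embedded.

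For $b\in[-2,2]$, let $\Gamma^b$ and $D^b_s$ be the results of translating in $v$ so that $b$ moves to the origin. Since $|z|<T/2$ on $\Gamma$, the Legendrians $D^b_T$ form an isotopy in $Y\setminus Z$. For $b=\pm2$, $D^b_s$ is a thickening of $\Gamma^b$ over $[-\frac12,\frac12]$ which satisfies the hypotheses of Proposition \ref{p:retract}. Hence $L_0\oplus\sigma_T$ and $L_1\oplus\sigma_T$ are isotopic in $Y\setminus Z$. By Lemma \ref{l:stop}, $L_0\times S^1$ and $L_1\times S^1$ are Legendrian isotopic. Now apply Proposition \ref{p:circle} in $X\times T^*S^1$.
\end{proof}

\subsection{Homotopies of generating families}

We now take $X=T^*M$, so that $Y=J^1(M\times\R^N)$.

\begin{theorem}\label{thm:isotopy}
Suppose that the closed exact Lagrangians $L_0,L_1\subset T^*M$ are generated by homotopic tame twisted generating families of rank $N$, where $N\geq3$ and $N+\dim M\geq6$. Then $L_0\times S^N$ and $L_1\times S^N$ are Legendrian isotopic in $J^1(M\times S^N)$. Moreover, $L_0\times S^N\times S^1$ and $L_1\times S^N\times S^1$ are Hamiltonian isotopic.
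\end{theorem}

\begin{proof}
We can write the homotopy as $(V,A_\tau,F_\tau)$, $\tau\in[0,1]$, with a fixed bundle $V$. Choose a metric on $V$, and write $|u|$ for the length of $u\in V$. By tameness there are constants $R$ and $T$ such that, on all the graphs $\widehat A_\tau(j^1F_\tau)$,
$$|v|\geq1\ \text{ where }|u|\geq R,\qquad |z|<T/2\ \text{ where }v=0.$$
Take $R'>R$, and a function $\rho(|u|)$ on the disk bundle $V'=\{|u|\leq R'\}$ as in section \ref{s:leg}, equal to $1$ for $|u|\leq R$. Put
$$\Gamma^\tau=\widehat A_\tau(j^1F_\tau|_{V'}),\qquad D^\tau_s=\widehat A_\tau\bigl(j^1(F_\tau\pm s\rho^{3/2})\bigr),\quad 0<s\leq T.$$
Each $D^\tau_s$ is a closed embedded Legendrian.

The coordinate $v\circ\widehat A_\tau$ is a linear function of $u$ and the fiber derivative, with bounded coefficients. By taking $R'$ large we can make the fiber derivative of $T\rho^{3/2}$ so small that adding or subtracting it changes $v$ by at most $\frac12$. Then $|v|\geq\frac12$ on the part of $D^\tau_s$ where $|u|\geq R$. It follows that $D^\tau_s$ is a thickening of $\Gamma^\tau$ over any ball $B$ of radius less than $\frac12$. In particular, $|z|>T/2$ at the points of $D^\tau_T$ with $v=0$. So $D^\tau_T$, $\tau\in[0,1]$, is a Legendrian isotopy in $Y\setminus Z$.

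We check that Proposition \ref{p:retract} applies for $\tau=0,1$. The family generates $L_\tau$, so hypothesis (1) holds when $B$ is small. Then $\Gamma^\tau|_B\cong L_\tau\times B$ is a tubular neighborhood of $L_\tau$ in $\Gamma^\tau\cong V'$. The composition $L_\tau\to V'\to M$ is the usual projection. By Theorem \ref{thm:AK}, the inclusion $\Gamma^\tau|_B\subset\Gamma^\tau$ is therefore a simple homotopy equivalence. Let $W$ be the closure of its complement. Since $N\geq3$, the inclusions of $W$ and of its two boundary components into $\Gamma^\tau$ are isomorphisms on $\pi_1$. By excision in the universal cover and duality, $W$ is an $h$-cobordism with zero torsion. It has dimension at least six, so it is a product by the $s$-cobordism theorem. This is hypothesis (2).

We conclude that $L_0\oplus\sigma_T$ and $L_1\oplus\sigma_T$ are isotopic in $Y\setminus Z$. Lemma \ref{l:stop} gives the first claim, and Proposition \ref{p:circle}, applied in $T^*(M\times S^N)$, gives the second.
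\end{proof}

\section{Counting stable isotopy classes}\label{s:counting}

\subsection{From twisted tubes to twisted generating families}

For each closed exact Lagrangian $L\subset T^*M$, make a choice of the data in Theorem \ref{thm:ACGK}(1). Let $\mathfrak t(L)\in[M,\cB]$ be the class of its twisted tube. We will not need to know whether this class depends on the choice.

\begin{prop}\label{p:global}
Every closed exact Lagrangian in $T^*M$ is generated by a tame twisted generating family. If $\mathfrak t(L_0)=\mathfrak t(L_1)$, then $L_0$ and $L_1$ are generated by homotopic tame twisted generating families.
\end{prop}

\begin{proof}
Let $\Pi_n=\{\eta=0\}\subset T^*\R^n$. For every $C^1$ function $f$ on $\R^n$, the Legendre transform $\ell(f)$ projects bijectively to $T^*\R^n/\Pi_n$. We have $\ell(f\oplus q)=\ell(f)\oplus\ell(q)$. If $q$ is a nondegenerate quadratic form, then $\ell(q)=j^1q^*$ for a quadratic form $q^*$ in $v$.

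Start with a twisted tube $(g_i,q_{ij})$, and take $N\geq\max n_i$. Over each $M_i$ we choose a family of pairs $(r_i,W_i)$. Here $r_i$ is a possibly degenerate quadratic form on $\R^{N-n_i}$, and $W_i\subset T^*\R^{N-n_i}$ is a Lagrangian subspace transverse to the graph of $dr_i$. We require that for $i<j$,
$$r_i=q_{ij}^*\oplus r_j,\qquad W_i=\Pi_{n_j-n_i}\oplus W_j\qquad\text{over }M_i\cap M_j.$$
Such pairs exist by descending induction on $i$. Indeed, these equations prescribe $(r_i,W_i)$ on $M_i\cap\bigcup_{j>i}M_j$, and they are consistent because $q_{ik}=q_{ij}\oplus q_{jk}$. The space of pairs $(r,W)$ is an affine bundle over a vector space, so after shrinking the cover slightly the prescribed family extends over $M_i$.

Now let $f_i$ be any functions on $M_i\times\R^{n_i}$ with $f_j=f_i\oplus q_{ij}$ and $|\nabla_u(f_i-g_i)|=o(|u|)$. For $x\in M_i$ put
$$\Gamma_x=\ell(f_i(x,\cdot))\oplus j^1r_i(x)\subset J^1\R^N,\qquad W_x=\Pi_{n_i}\oplus W_i(x)\subset T^*\R^N.$$
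These do not depend on $i$, and $\Gamma_x$ projects bijectively to $T^*\R^N/W_x$. Let $V$ be the orthogonal complement of the Lagrangian subbundle $W$. The symplectic form identifies $W$ with $V^*$, which gives an isomorphism $A:V\oplus V^*\to M\times T^*\R^N$. There is then a unique function $F$ on $V$ with $\Gamma_x=A_x(j^1F_x)$ for all $x$.

On $\Gamma_x$ the coordinate $v$ equals $(\nabla_uf_i,v')$, where $v'\in\R^{N-n_i}$ is the variable of $r_i$. On compact subsets of $M_i$, $|\nabla_ug_i|$ is bounded above and below by positive multiples of $|u|$. Hence the fiber derivative of $F$ grows at most linearly along the fibers of $V$, and $|v|$ grows at least linearly. In particular $v$ is proper.

Take $f_i=F_i$ as in Theorem \ref{thm:ACGK}(1). The $q_{ij}$ are then smooth, and we can choose $(r_i,W_i)$ smooth. We get a tame twisted generating family. The slice over $v=0$ is cut out by $\nabla_uF_i=0$ and $v'=0$, and $r_i$ vanishes to second order there. So this family generates $L$.

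Suppose that $\mathfrak t(L_0)=\mathfrak t(L_1)$. By Theorem \ref{thm:ACGK}(2), the two twisted tubes are the ends of a twisted tube over $M\times[0,1]$. Carry out the construction over $M\times[0,1]$ with $f_i=g_i$, making choices which are smooth on the ends. At each end, continue with the functions $f_i=g_i+\tau(F_i-g_i)$, $\tau\in[0,1]$. This gives a path of triples $(V,A,F)$ joining a family which generates $L_0$ to one which generates $L_1$. Along the path, $A$, $F$ and the fiber derivative of $F$ are continuous. By the linear growth estimates, $v$ remains proper under a small perturbation of $A$ and a bounded perturbation of the fiber derivative. We can therefore approximate the path by a smooth tame homotopy with the same ends.
\end{proof}

\subsection{Transporting generating families}

The remaining implication of Theorem \ref{thm:main} follows from a standard use of Theorem \ref{thm:chekanov}, as in \cite{EG}.

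\begin{prop}\label{p:transport}
Stably isotopic closed exact Lagrangians $L_0,L_1\subset T^*M$ are generated by homotopic tame twisted generating families.
\end{prop}

\begin{proof}
Let $H_t$ be a compactly supported Hamiltonian on $T^*(M\times P)$ whose flow carries $L_0\times P$ to $L_1\times P$. By Proposition \ref{p:global}, $L_0$ has a tame twisted generating family. Pull it back to a family $(V,A,F)$ over $M\times P$, with graph $\Gamma$. This family generates $L_0\times P$.

Let $\chi(v)$ be a compactly supported function equal to $1$ near $0$. The contact flow of $\chi(v)H_t$ on $J^1(M\times P\times\R^N)$ preserves $v$, so by tameness it moves only a compact part of $\Gamma$. It carries $\Gamma$ to a Legendrian $\Gamma'$ which is transverse to $\{v=0\}$ and whose slice over $0$ is $L_1\times P$.

Apply $\widehat A^{-1}$ and subtract $j^1F$. This identifies $\Gamma$ with the zero section of $J^1V$, and $\Gamma'$ with its image under a compactly supported isotopy. Both extend over the fiberwise one-point compactification $\overline V$, which is a closed manifold. By Theorem \ref{thm:chekanov}, the extension of $\Gamma'$ is generated by a function $Q(w)+g$ on $\overline V\times\R^K$, with $Q$ a nondegenerate quadratic form and $g$ compactly supported.

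Let $A'$ be the direct sum of $A$ with the map $(w,p_w)\mapsto(p_w,-w)$, and consider the families
$$(V\oplus\R^K,\ A',\ F+Q+\tau g),\qquad\tau\in[0,1].$$
The fiber derivative of $g$ on $V\oplus\R^K$ is bounded, so they form a tame homotopy. Take the slice in two steps, first in the $\R^K$ variables and then in $v$. This shows that the family with $\tau=0$ generates $L_0\times P$, and the family with $\tau=1$ generates $L_1\times P$.

Finally, restrict the homotopy to $M\times\{b\}$ for a point $b\in P$. The projections $L_i\times P\to P$ are submersions, so $0$ is still a regular value at both ends. The restricted families generate $L_0$ and $L_1$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (1)$\Rightarrow$(2) is Proposition \ref{p:transport}. The rank of a homotopy can be raised at will, so (2)$\Rightarrow$(3) is Theorem \ref{thm:isotopy}. Clearly (3) implies (1).

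Suppose that $L$ is generated by $Q+g$, with $Q$ a nondegenerate quadratic form and $g$ compactly supported. Then $Q+\tau g$ is a tame homotopy to the family $Q$, which generates the zero section. So $L$ is stably isotopic to the zero section. Conversely, suppose that $L\times P$ is Hamiltonian isotopic to the zero section. Theorem \ref{thm:chekanov} gives a generating family quadratic at infinity for $L\times P$, and its restriction to $M\times\{b\}$ generates $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By Proposition \ref{p:global} and Theorem \ref{thm:main}, Lagrangians with the same class $\mathfrak t(L)$ are stably isotopic. So the number of stable isotopy classes is at most the cardinality of $[M,\cB]$. By Corollary \ref{c:B}, $\cB$ is simply connected and has finite homotopy groups. Since $M$ is a finite complex, obstruction theory gives
$$\#[M,\cB]\ \leq\prod_{i\leq\dim M}\#H^i(M;\pi_i\cB)\ <\ \infty.\qedhere$$
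\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
If $\dim M\leq7$, then by Corollary \ref{c:B} the only factor of the product above which can be nontrivial is $H^4(M;\pi_4\cB)$, and $\pi_4\cB$ has odd order. This factor vanishes if $\dim M\leq3$. It also vanishes if $H^4(M;\Z/p)=0$ for all odd primes $p$, by filtering the coefficient group. In either case there is a single stable isotopy class, which contains the zero section.
\end{proof}

\end{document}
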